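\documentclass[leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}
\newtheorem{Cor}{Corollary}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\cd}{{\cal D}}
\newcommand{\ce}{{\cal E}}
\newcommand{\cg}{{\cal G}}
\newcommand{\co}{{\cal O}}
\newcommand{\cp}{{\cal P}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cs}{{\cal S}}
\newcommand{\ct}{{\cal T}}
\newcommand{\cu}{{\cal U}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\va}{\varphi}
\newcommand{\vep}{\varepsilon}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\one}{{\mathbf 1}}

\title{Generalized Morse sequences with long blocks and the prime number theorem}
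\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove a prime number theorem, at every point, for the system generated by any continuous generalized Morse sequence whose successive lengths satisfy $\log q_{k+1}=o(\sqrt{q_k})$. More generally, under this growth condition it holds for all uniquely ergodic subshifts which are built from boundedly many words of each length $q_k$ and whose rational eigenfunctions are continuous. The main step is an unconditional inverse theorem: if a bounded $Q$-periodic function is biased on the primes of many intervals of length $Q$ below $X$, where $Q/\log^2X\to\infty$ and $Q=X^{o(1)}$, then it correlates with a Dirichlet character. For each $c>0$, a sequence of the Thue-Morse type with $\log q_{k+1}\leq cq_k$ for large $k$ is constructed for which the prime number theorem fails.
\end{abstract}

\section{Introduction}
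This article is about the values taken at prime places by the generalized Morse sequences of Keane \cite{Ke}. Let $b^0,b^1,\ldots$ be 0-1 blocks of length at least~2, all beginning with~0. Put $q_0=1$, $q_{k+1}=q_k|b^k|$, and write each $n\geq0$ as $\sum_kn_kq_k$ with $0\leq n_k<|b^k|$. The {\em generalized Morse sequence} $x=b^0\times b^1\times\ldots$ is given by
$$x(n)=b^0(n_0)+b^1(n_1)+\ldots\pmod 2.$$
It generates a subshift $\co(x)\subset\{0,1\}^{\Z}$, on which the shift $T$ commutes with the interchange $\tau$ of the two symbols. One calls $x$ {\em continuous} if this subshift is strictly ergodic and the spectrum is continuous on the functions satisfying $F\circ\tau=-F$.

A topological system $(Y,T)$ satisfies a {\em prime number theorem} (PNT) if the limit
\beq\label{pnt}
\lim_{X\to\infty}\frac1{\pi(X)}\sum_{p\leq X}F(T^py)
\eeq
exists for all $F\in C(Y)$ and all $y\in Y$.\footnote{The letter $p$ always denotes a prime, and $\pi(X)$ is the number of $p\leq X$.} This is the counterpart for primes of the M\"obius orthogonality in Sarnak's conjecture. Zero entropy is not enough for it, and the problem of finding sufficient conditions is also due to Sarnak, see \cite{Fr-Ka-Le}, \cite{Ka-Le-Ra}.

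El Abdalaoui, Kasjan and Lema\'nczyk \cite{Ab-Ka-Le} set two tasks for Morse systems: to treat all points and all continuous functions, and to allow blocks $b^k$ of any length. For the M\"obius function they did both when $x$ is {\em of the Thue-Morse type}, that is, when $(b^k)$ contains arbitrarily long runs of the block $01$. Further classes were treated in \cite{Fe-Ku-Le-Ma}, \cite{Mu}, \cite{Ve}, and the logarithmic version follows from \cite{Fr-Ho}. The two-point Chowla and Elliott estimates recently announced in \cite{Op1} give, by the Cauchy-Schwarz inequality, the M\"obius orthogonality of every generalized Morse sequence.

Much less is known about primes. Mauduit and Rivat \cite{Ma-Ri} settled the case of the Thue-Morse sequence, Green \cite{Gr} and Bourgain \cite{Bo} dealt with blocks of length~2, and M\"ullner \cite{Mu} with automatic sequences. Fr\k{a}czek, Kanigowski and Lema\'nczyk \cite{Fr-Ka-Le} proved a PNT for Toeplitz sequences with few unfilled places. In a Morse system their result covers the functions with $F\circ\tau=F$. The method of Mauduit and Rivat needs digits of $n\leq X$ at scales which are powers of $X$, and for long blocks there may be none. For instance, if $X=q_{k+1}$ is about $\exp(q_k^{2/5})$, then on $[0,X)$
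\beq\label{ab}
(-1)^{x(n)}=\alpha(n)\beta(n),
\eeq
where $\beta$ has period $Q=q_k\approx(\log X)^{5/2}$, while $\alpha$ is an {\em arbitrary} sign, constant on the intervals $[aQ,(a+1)Q)$. To handle all such $\alpha$ we need cancellation among the primes of almost every one of these intervals. By comparison, the number of primes in almost all intervals of length $Q$ is known for $Q\geq X^{2/15+\vep}$ \cite{Gu-Ma}, and for $Q/\log^2X\to\infty$ under the Riemann hypothesis \cite{Se}.

Our main result (Theorem~\ref{tpnt} and Corollary~\ref{cmorse}) is that the system of {\em every} continuous generalized Morse sequence with
\beq\label{growth}
\log q_{k+1}=o(\sqrt{q_k})
\eeq
satisfies a PNT. In particular, $x(p)=0$ for asymptotically half of the primes. The symmetry $\tau$ plays no role: the theorem holds for every uniquely ergodic subshift which, for each $k$, is made of at most $r$ words of length $q_k$, provided that its rational eigenfunctions are continuous. The spectrum need not be singular, and the word complexity need not be bounded by any polynomial. Some condition like~(\ref{growth}) is necessary, since a PNT can fail when $\log q_{k+1}\leq cq_k$, however small $c>0$ is (Proposition~\ref{pcounter}). We do not know what happens between these two rates, and we obtain no error term.

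The arithmetic input is Theorem~\ref{tblocks}. It says that, unconditionally and as soon as $Q/\log^2X\to\infty$ and $Q=X^{o(1)}$, an arbitrary bounded $Q$-periodic function cancels over the primes of almost all intervals $[aQ,(a+1)Q)$, unless it correlates with a Dirichlet character whose modulus is a bounded multiple of $Q$.

The first step of its proof is borrowed from the determinant method of OpenAI \cite{Op2}, developed further in \cite{Lu-Wa-Wu} and \cite{Hu}: the difference $ml-m'l'$ is read as the determinant of the vectors $(m,l')$ and $(m',l)$. In those works the cancellation comes from dilations by small primes, which are not available for~(\ref{ab}). We first remove the sieve weights, in the spirit of \cite{Gr-Ta}. Then we delete one prime factor from the determinant, by a large sieve argument related to \cite{Ka}, and what is left is a count of collisions of a random linear map.

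Section~\ref{slattice} contains the counting lemmas. Bilinear sums are estimated in Sections~\ref{ssieve} and~\ref{slocal}, and sums over primes in Section~\ref{sprimes}. In Section~\ref{schar} we show that our sequences can correlate only with characters of bounded conductor. The PNT is deduced in Section~\ref{spnt}, and Section~\ref{smorse} returns to Morse sequences. Apart from standard ergodic theory, the proofs use only the fundamental lemma of the sieve, the large sieve, and the prime number theorem in a fixed progression.

\section{Lattice points with small determinants}\label{slattice}
Throughout, $C$ is an absolute constant which may change from line to line, and $e(t)=e^{2\pi it}$. For $n\neq0$ and a parameter $w\geq2$ set
$$\psi(n)=\frac{|n|}{\va(|n|)},\qquad \eta(n)=\min\Big(1,\frac1w+\sum_{p|n,\,p>w}\frac1p\Big).$$
We have $\psi(mn)\leq\psi(m)\psi(n)$ and $\psi(n)\ll\log\log(|n|+16)$. Since $\sum_{n\leq t}\eta(n)\ll t/w$, the standard bound on the left below implies the one on the right:
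\beq\label{moments}
\sum_{n\leq t}\psi(n)^C\ll t,\qquad \sum_{n\leq t}\psi(n)^C\eta(n)\ll tw^{-1/2}.
\eeq
If $c_p=O(p^{-2})$ for $p\nmid n$ and $c_p=O(1/p)$ for $p|n$, then, for any set of primes $p>w$,
\beq\label{euler}
\prod_p(1+c_p)=1+O\big(\psi(n)^C\eta(n)\big).
\eeq
We use the fundamental lemma of the sieve (\cite{Fr-Iw}, Chapter~6) in the following form.

\begin{Lemma}\label{lfund}
Let $\ct$ be a set of primes $p\leq z$, let $u\geq1$, $D=z^u$, and let $E_p$, $p\in\ct$, be subsets of a finite set $E$. Assume that $0\leq\gamma_p\leq\min(60/p,59/60)$ and that
$$\Big|E\cap\bigcap_{p|d}E_p\Big|=N_0\prod_{p|d}\gamma_p+O(R)$$
for all square-free $d\leq D$ composed of primes from $\ct$. Then
$$\Big|E\setminus\bigcup_{p\in\ct}E_p\Big|=N_0\big(1+O(e^{-u})\big)\prod_{p\in\ct}(1-\gamma_p)+O(DR).$$
\end{Lemma}

Denote by $\cg_\Delta(n)$ the set of $2\times2$ matrices modulo $n$ of determinant $\Delta$ whose first row is primitive modulo $n$.

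\begin{Lemma}\label{lequi}
Let $\Delta\neq0$ and $n,J\geq1$ be integers, $R\geq2$, and let $\Omega\subset(0,R]\times[-R,R]$ be convex. Consider the integer matrices with rows $\bx,\by$ such that $\bx\in\Omega$ is primitive, $\det(\bx,\by)=\Delta$ and $0<y_1/x_1\leq J$. The number of them which reduce to a given element of $\cg_\Delta(n)$ is
$$\frac{6}{\pi^2}\cdot\frac{J\,{\rm area}(\Omega)}{|\cg_\Delta(n)|}+O(JR\log R+R^2).$$
\end{Lemma}
\begin{proof}
By M\"obius inversion, there are ${\rm area}(\Omega)n^{-2}\prod_{p\nmid n}(1-p^{-2})+O(R\log R)$ choices of $\bx$. Given $\bx$, the second rows are $\by^*+j\bx$, with $j$ running over $J$ consecutive integers, and the congruence selects one class of $j$ modulo $n$. Finally, $|\cg_\Delta(n)|=n^3\prod_{p|n}(1-p^{-2})$.
\end{proof}

Until the end of Section~\ref{sprimes}, $X$ tends to infinity along some sequence, and $Q=Q(X)$ is an integer with
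\beq\label{rangeQ}
Q/\log^2X\to\infty,\qquad \log Q=o(\log X).
\eeq
Fix $0<\delta\leq1/4$, $u\geq1$ and $w\geq2$. Terms $o(1)$ may depend on these parameters, while implied constants do not, unless this is indicated. Let $X^\delta\leq M\leq X$, let $J\geq X^\delta$ be an integer, and put
$$H=M^2J,\quad L=Q\prod_{p\leq w}p,\quad \cs=\{p:p|L\},\quad \cp=\{p\leq X^{\delta/(10u)}\}.$$
For $X$ large, $\cp$ contains $\cs$ and all primes up to $12Q$. For $\ct\in\{\cs,\cp\}$ let $V_\ct=\prod_{p\in\ct}(1-1/p)$, and write $\theta=V_\cs=\va(L)/L$ and $V=V_\cp$. Then $V\asymp u/(\delta\log X)$, so $V^2Q\to\infty$.

By a {\em point} we mean a column vector $P=(x_P,y_P)\in\Z^2$ with $M/2\leq x_P\leq3M$. Its {\em content} is $\gcd(x_P,y_P)$. It is {\em $\ct$-free} if no prime of $\ct$ divides $x_Py_P$, and a tuple is $\ct$-free if all its points are. Write $[P,P']=x_Py_{P'}-x_{P'}y_P$. Since $x_{P'}[P,P'']=x_{P''}[P,P']+x_P[P',P'']$,
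\beq\label{triangle}
|[P,P']|\leq Q,\ |[P',P'']|\leq Q\quad\Longrightarrow\quad|[P,P'']|\leq12Q.
\eeq
For $2\leq k\leq5$, a {\em $k$-configuration} is a tuple of points $(P_1,\ldots,P_k)$ with
$$0<y_{P_1}/x_{P_1}\leq J,\qquad 0<|[P_i,P_j]|\leq12Q\quad(i\neq j).$$
We attach to it the number $\cd=\prod_{i<j}[P_i,P_j]$, and the number $\eta^*$ equal to $1$ if some $P_i$ has content larger than $w$, and to $\eta(\cd)$ otherwise.

\begin{Lemma}\label{lcount}
Summing over all $k$-configurations, we have
$$\sum\psi(\cd)^C\ll HQ^{k-1},\qquad\sum\psi(\cd)^C\eta^*\ll HQ^{k-1}w^{-1/2}.$$
There are $O(H\psi(\Delta))$ 2-configurations with $[P_1,P_2]=\Delta$.
\end{Lemma}
\begin{proof}
All points involved have $|y_P/x_P|\leq2J$ and content $d\leq12Q$. There are $O(H/d^2)$ such points of content $d$. If $P$ is one of them, then $[P,P']=dt$ with $t\in\Z$, and each value of $t$ comes from at most $6d$ points $P'$. Summation over $d|\Delta$ gives the last assertion.

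To estimate a sum involving $[P_i,P_j]=dt$, choose first $P_i$, then $t$ with $0<|t|\leq12Q/d$, then $P_j$, and then each remaining point in $O(Q)$ ways. As $\psi(\cd)^C\leq\sum_{i<j}\psi([P_i,P_j])^{10C}$, the first bound follows from~(\ref{moments}). In the same way, $O(HQ^{k-1}/p)$ configurations have $p|\cd$, and $O(HQ^{k-1}/w)$ have a content larger than $w$. Hence $\sum\eta^*\ll HQ^{k-1}/w$, and the Cauchy-Schwarz inequality gives the second bound.
\end{proof}

A {\em shape} $\Sigma$ is the set of all $k$-configurations in one orbit of $SL_2(\Z)$. The orbit contains a tuple $(v_1,\ldots,v_k)$ with $v_1=(d,0)$, $v_2=(t',t)$, $d>0$, $0\leq t'<|t|$ and $d|t|\leq12Q$. The other $v_i$ are fixed by the determinants, so there are $Q^{O(1)}=X^{o(1)}$ shapes. The members of $\Sigma$ are written uniquely as $(gv_1,\ldots,gv_k)$, $g\in SL_2(\Z)$. The numbers $\cd$ and $\eta^*$ are constant on $\Sigma$.

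Let $\pi_p$ be the proportion of $g\in SL_2(\Z/p\Z)$ for which no coordinate of any $gv_i$ vanishes. If $p$ divides the content of some $v_i$, then $\pi_p=0$. Otherwise the $v_i$ span some number $t\leq k$ of lines modulo $p$, with $t=k$ when $p\nmid\cd$. The kernels of the two rows of $g$ form a uniformly distributed pair of distinct lines, so
\beq\label{pip}
\pi_p=\frac{(p+1-t)(p-t)}{(p+1)p}=1-\frac{2t}p+O(p^{-2}).
\eeq

\begin{Lemma}\label{lshape}
(i) Let $\Sigma'\subset\Sigma$ be obtained by prescribing $g$ modulo $L$ and an interval for each $x_{P_i}$. If the members of $\Sigma'$ are $\cs$-free, then the number of $\cp$-free ones is
$$|\Sigma'|\big(1+O(e^{-u})\big)\prod_{p\in\cp\setminus\cs}\pi_p+O(HX^{-\delta/10}).$$
(ii) For $\ct\in\{\cs,\cp\}$, the number of $\ct$-free members of $\Sigma$ is
$$\ll V_\ct^{2k}\psi(\cd)^C|\Sigma|+HX^{-\delta/20}.$$
\end{Lemma}
\begin{proof}
The intervals confine the first row of $g$ to a convex subset of $(0,6M]\times[-6M,6M]$, and $P_1$ is $d$ times the first column of $g$. So Lemma~\ref{lequi} applies, with $\Delta=1$ and the error $O(HX^{-\delta/2})$ for each residue class. If some $\pi_p$ in (i) vanishes, there is nothing to prove. Otherwise we use Lemma~\ref{lfund} with $D=X^{\delta/10}$ and $R=D^3HX^{-\delta/2}$, since a condition on $g$ modulo a number not exceeding $D$ involves at most $D^3$ classes. This gives (i). By~(\ref{pip}), $\prod_{p\in\ct}\pi_p\ll V_\ct^{2k}\psi(\cd)^C$. Now (ii) for $\cs$ follows from Lemma~\ref{lequi} with $n=L$, and for $\cp$ by summing (i) over the classes modulo $L$.
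\end{proof}

\begin{Cor}\label{ctuples}
Let $\ct\in\{\cs,\cp\}$. There are $O(V_\ct^{2k}HQ^{k-1})$ $\ct$-free tuples $(P_1,\ldots,P_k)$ in which $(P_1,P_2)$ is a configuration and all $|[P_i,P_j]|\leq12Q$. Only $o(V_\ct^{2k}HQ^{k-1})$ of them are not configurations.
\end{Cor}
\begin{proof}
Configurations are counted by Lemmas~\ref{lshape} and~\ref{lcount}. In any other tuple two points are parallel, and all contents are still at most $12Q$. By the proof of Lemma~\ref{lcount} there are $O(HQ^{k-2}\log Q)$ such tuples, which is enough for $\cs$. For $\cp$ all contents are~1, so parallel points coincide. The distinct points then form a shorter configuration, and we use $V^2Q\to\infty$.
\end{proof}

\section{Bilinear sums. Removing the sieve}\label{ssieve}
Given an integer $s$ with $-Q<s\leq0$, we call the intervals $I_a=s+aQ+[0,Q)$, $a\in\Z$, {\em cells}. Let $\beta:\Z\to\C$ be $Q$-periodic with $|\beta|\leq1$. For $K\geq1$ define
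$$\|\beta\|_K=\max_{\chi,A}\frac1{\va(Q)}\Big|\sum_{n\in A}\beta(n)\chi(n)\Big|.$$
Here $\chi$ runs over the Dirichlet characters to the moduli $jQ$, $j\leq K$, and $A$ over the arithmetic progressions of difference at most $K$ contained in an interval of length $Q$. Until the end of Section~\ref{sprimes} we assume that
\beq\label{unif}
\|\beta\|_K\to0\quad\mbox{for each fixed }K,
\eeq
and that $\alpha:\Z\to\C$ is constant on each cell, with $|\alpha|\leq1$. All these objects may depend on $X$.

Let $M\geq X^\delta$, $N\geq MX^\delta$, $MN\leq X$, and take $J=\lceil2N/M\rceil$, so that $H\asymp MN$. We will study
\beq\label{bil}
S=\sum_{M<m\leq2M}\ \sum_{N<l\leq2N}a_mb_l\,\alpha(ml)\beta(ml),
\eeq
where $|a_m|,|b_l|\leq1$ and both sequences are supported on integers without prime factors $p\leq X^\delta$.

For two points put $\kappa(P,P')=\beta(x_Py_{P'})\ov{\beta(x_{P'}y_P)}$ if $x_Py_{P'}$ and $x_{P'}y_P$ lie in the same cell, and $\kappa(P,P')=0$ otherwise. This number vanishes unless $|[P,P']|<Q$, and it depends only on $[P,P']$ and on $P,P'$ modulo $Q$. Let $\omega=4\int_0^{1/4}\one_{[1-v,2+v]}\,dv$, a Lipschitz function equal to~1 on $[1,2]$. For a 2-configuration $G=(P_1,P_2)$ and $\ct\in\{\cs,\cp\}$ set
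$$Z_\ct(G)=\frac1{V_\ct^2Q}\sum_{P\ \ct\text{-free}}\omega(x_P/M)\,\kappa(P_1,P)\ov{\kappa(P_2,P)},$$
$$\Theta_\ct=\frac1{V_\ct^4HQ}\sum_{G\ \ct\text{-free}}|Z_\ct(G)|^2.$$

\begin{Lemma}\label{lcs}
We have $|S|\ll V^2H\big(\Theta_\cp^{1/8}+o(1)\big)$.
\end{Lemma}
\begin{proof}
The Cauchy-Schwarz inequality over the $O(H/Q)$ cells involved gives
$$|S|^2\ll\frac HQ\sum a_mb_l\ov{a_{m'}b_{l'}}\,\beta(ml)\ov{\beta(m'l')},$$
the sum being over $ml$ and $m'l'$ in the same cell. Put $P=(m,l')$, $P'=(m',l)$ and $U(P)=a_m\ov{b_{l'}}$. The summand becomes $U(P)\ov{U(P')}\kappa(P,P')$.

If $P$ or $P'$ is not primitive, its content exceeds $X^\delta>Q$, which forces $ml=m'l'$. There are $O(V^2H)$ pairs $(m,l)$ with $a_mb_l\neq0$, and each such $ml$ has $O_\delta(1)$ divisors. So these terms contribute $O_\delta(V^2H)=o(V^4HQ)$ to the sum. Redefine $U$ to be zero at the imprimitive points, and let $S_1$ be the resulting sum.

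The support of $U$ consists of $O(V^2H)$ points, all $\cp$-free. Hence
$$|S_1|^2\ll V^2H\sum_{P\ \cp\text{-free}}\omega(x_P/M)\Big|\sum_{P_1}U(P_1)\kappa(P_1,P)\Big|^2.$$
Expand the square. By Corollary~\ref{ctuples}, the terms with $P_1=P_2$ give $O(V^4HQ+V^2H)=o(V^6HQ^2)$. In the other nonzero terms $(P_1,P_2)$ is a configuration, by~(\ref{triangle}). They give at most $V^2Q\sum_{G\ \cp\text{-free}}|Z_\cp(G)|\ll V^6HQ^2\Theta_\cp^{1/2}$. Thus $|S_1|\ll V^4HQ(\Theta_\cp^{1/4}+o(1))$.
\end{proof}

\begin{Lemma}\label{ltransfer}
We have $|\Theta_\cp-\Theta_\cs|\ll e^{-u}+w^{-1/2}+o(1)$.
\end{Lemma}
\begin{proof}
Expand $|Z_\ct|^2$. By Corollary~\ref{ctuples}, up to $o(1)$ we obtain $(V_\ct^8HQ^3)^{-1}$ times a sum over the $\ct$-free 4-configurations. Write both factors $\omega$ as averages of indicators of intervals. Once the shape and $g$ modulo $L$ are fixed, the product of the four values of $\kappa$ is constant. So Lemma~\ref{lshape}, first (i) and then (ii), gives
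$$|\Theta_\cp-\Theta_\cs|\ll\frac1{HQ^3}\sum\psi(\cd)^C\big(|\mathfrak S-1|+e^{-u}\mathfrak S\big)+o(1),$$
where the sum is over all 4-configurations and $\mathfrak S=\prod_{p\in\cp\setminus\cs}\pi_p(1-1/p)^{-8}$. By~(\ref{pip}) and~(\ref{euler}), $|\mathfrak S-1|\ll\psi(\cd)^C\eta^*$. It remains to apply Lemma~\ref{lcount}.
\end{proof}

\section{Bilinear sums. Random matrices of a given determinant}\label{slocal}
Our aim now is to bound $\Theta_\cs$. Let $\cR$ be the set of integers in $[s,s+L)$ which are coprime to $L$. Choose four intervals, each inside one of the cells which make up $[s,s+L)$. Let $\beta_1,\ldots,\beta_4$ be the restrictions of $\beta\one_\cR$ to these intervals, and for $\rho\in\Z^2$ put
$$b(\rho)=\beta_1(\rho_1)\ov{\beta_2(\rho_2)},\qquad b'(\rho)=\beta_3(\rho_1)\ov{\beta_4(\rho_2)}.$$
All estimates below are uniform in the choice of the intervals.

Let $\Zh=\prod_p\Z_p$, and let $G$ be a matrix over $\Zh$ with rows $\bx,\by$ and determinant $\Delta\in\Z\setminus\{0\}$. Denote by $\ce(G)$ the set of $(\rho,\rho')\in\cR^2\times\cR^2$ for which there are $\xi,\zeta\in\Zh$ with
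\beq\label{defE}
\zeta\bx-\rho=\xi\by-\rho'\in L\Zh^2.
\eeq
In this case, with $h=\rho-\rho'$, we have
\beq\label{cramer}
\Delta\xi=\det(h,\bx),\qquad\Delta\zeta=\det(h,\by).
\eeq
Therefore $\ce(G)$ depends only on $\Delta$ and on $G$ modulo $L\Delta$, and a member of $\ce(G)$ is determined by $h$. If $G$ is an integer matrix, then $\xi$ and $\zeta$ are integers.

Write $\E_\Delta$ for the expectation when $\bx$ is uniformly distributed among the primitive vectors of $\Zh^2$, and $\by$ is then uniformly distributed on the coset $\{\det(\bx,\by)=\Delta\}$ of $\Zh\bx$. This distribution is a product over the primes, and its reduction modulo $n$ is uniform on $\cg_\Delta(n)$. Let $\cu$ be the event that $\by$ is also primitive and that all four entries of $G$ are invertible modulo $L$. Put
$$\Psi(G)=\sum_{(\rho,\rho')\in\ce(G)}b(\rho)\ov{b'(\rho')},\qquad\Phi(\Delta)=\E_\Delta\big(\one_\cu|\Psi|\big).$$
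Clearly $\Phi(-\Delta)=\Phi(\Delta)$. We need to bound $\Phi(\Delta)$ for $\Delta$ of size $Q$. The first lemma allows us to pass to a smaller determinant, and the second one handles that case.

\begin{Lemma}\label{lremove}
If $\Delta\geq1$, $2\leq R\leq Q^{1/4}$ and $\Delta R\leq12Q$, then
$$\sum_{R\leq p<2R,\ p\nmid\Delta L}\max\Big(0,\Phi(p\Delta)-\frac{\Phi(\Delta)}p\Big)\ll\frac{L^2}{\Delta\sqrt R}.$$
\end{Lemma}
\begin{proof}
Compare the distributions for $\Delta$ and $p\Delta$ prime by prime. At the primes other than $p$, multiplication of $\by$ by the unit $p$ carries the first to the second, and affects neither $\cu$ nor the solvability of~(\ref{defE}). At $p$, condition~(\ref{defE}) is empty for $\Delta$. For $p\Delta$ it says that $h$ modulo $p$ lies on the line $\ell$ spanned by $\bx$, and this line is uniformly distributed.

Fix $G$ of determinant $\Delta$. Let $c(h)=b(\rho)\ov{b'(\rho')}$ if $h$ comes from $(\rho,\rho')\in\ce(G)$, and $c(h)=0$ otherwise. By the above, it is enough to show that
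\beq\label{lines}
\sum_{R\leq p<2R,\ p\nmid\Delta}\E_\ell\Big|\sum_{h\bmod p\in\ell}c(h)-\frac1p\sum_hc(h)\Big|\ll\frac{L^2}{\Delta\sqrt R}.
\eeq
The function $c$ is supported in $[-L,L]^2$, on the lattice $\Z^2\cap(\Zh\bx+\Zh\by)$ of index $\Delta$. Take a reduced basis $v_1,v_2$ of this lattice, with $|v_1|\leq|v_2|$, and write $h=iv_1+jv_2$. Then $i\ll A=L/|v_1|$ and $j\ll B=L/|v_2|$, where
$$AB\asymp L^2/\Delta,\qquad A\gg L/\sqrt\Delta\gg R^2,\qquad B\gg L/\Delta\gg R.$$
As $p\nmid\Delta$, the lines modulo $p$ are $j\equiv0$ and $i\equiv\lambda j$, $\lambda\in\Z/p\Z$. The first line contributes $O(AB/R)$ to~(\ref{lines}), and so do the terms with $p|j$ for the other lines. If $p\nmid j$, then $\lambda j$ runs over all residues. For each fixed $j$, the large sieve (\cite{Iw-Ko}, Chapter~7) gives
$$\sum_{p<2R}p\sum_{r\bmod p}\Big|\sum_{i\equiv r}c(iv_1+jv_2)-\frac1p\sum_ic(iv_1+jv_2)\Big|^2\ll(A+R^2)A\ll A^2.$$
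By the Cauchy-Schwarz inequality this $j$ contributes $O(A/\sqrt R)$, and~(\ref{lines}) follows on summing over $j$.
\end{proof}

\begin{Lemma}\label{lhash}
For each fixed $q_*\geq1$, uniformly in $1\leq\Delta\leq12Q/\log Q$,
$$\Phi(\Delta)\ll\theta^6\frac{L^2}\Delta\psi(\Delta)\Big(\sum_{q|\Delta,\ q>q_*}q^{-1/3}+o(1)\Big).$$
\end{Lemma}
\begin{proof}
Assume that $\cu$ holds. Let $\sigma\equiv x_2/x_1\pmod L$ and
$$\Gamma=\{\rho\in\Z^2:\rho_2\equiv\sigma\rho_1\ ({\rm mod}\ L)\}.$$
For $\rho\in\Gamma$ choose $\zeta$ with $\zeta\bx-\rho\in L\Zh^2$. The class $c(\rho)$ of $(\zeta\bx-\rho)/L$ in $\Zh^2/(\Zh\bx+\Zh\by)$ does not depend on this choice. Define $c'(\rho')$ in the same way with $\by$ in place of $\bx$. Then~(\ref{defE}) is solvable exactly when $c(\rho)$ and $c'(\rho')$ are defined and equal. Hence $|\Psi|\leq\frac12(W+W')$, where
$$W=\sum_j\Big|\sum_{\rho\in\Gamma,\ c(\rho)=j}b(\rho)\Big|^2,$$
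and $W'$ is formed likewise from $c'$ and $b'$. The map $(\bx,\by)\mapsto(\by,-\bx)$ preserves the measure restricted to $\cu$, so it is enough to treat $W$.

The map $v\mapsto\det(\bx,v)$ identifies the quotient with $\Z/\Delta\Z$, and $c$ with the surjective homomorphism $\rho\mapsto\det(\rho,\bx)/L$. In particular $W$ depends only on $\bx$. The entries of $\bx$ are invertible modulo $L$ with probability $O(\theta^2)$. Given such an $\bx$, the entries of $\by$ are invertible with probability at most $\theta^2\psi(\Delta)$. Therefore
\beq\label{h1}
\E_\Delta(\one_\cu W)\ll\theta^4\psi(\Delta)\,\E W,
\eeq
where on the right $\bx$ is conditioned to have invertible entries modulo $L$. Under this condition $\sigma$ is uniform among the units modulo $L$.

Fix $\sigma$ and $q|\Delta$. We claim that the kernel of $c$ modulo $q$ equals any given subgroup of $\Gamma$ with probability at most $1/q$. It suffices to consider $q=p^j$. If $p\nmid L$, the kernel is given by the line of $\bx$ modulo $p^j$, which is uniformly distributed. If $p|L$, the values of $c$ on the basis $(1,\sigma),(0,L)$ of $\Gamma$ have the ratio $(\sigma-x_2/x_1)/L$, which is uniform in $\Z_p$. This proves the claim.

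Thus a given character of $\Gamma$ of order $q$ has the form $e(ac(\cdot)/q)$ with probability at most $1/q$. Parseval's identity, first on $\Z/\Delta\Z$ and then on $\Gamma/q\Gamma$, now yields
\beq\label{h2}
\E W\leq\frac1\Delta\sum_{q|\Delta}qW_q,\qquad W_q=\E_\sigma\sum_{\Lambda\in\Gamma/q\Gamma}\Big|\sum_{\rho\in\Lambda}b(\rho)\Big|^2.
\eeq
We will show that
\beq\label{h3}
W_q\ll\va(L)+\va(L)^2q^{-4/3}\quad\mbox{for all }q,
\eeq
\beq\label{h4}
W_q=o(\va(L)^2)\quad\mbox{for each fixed }q.
\eeq
Since $\sum_{q|\Delta}q\leq\Delta\psi(\Delta)=o(\va(L))$, the lemma follows from~(\ref{h1})--(\ref{h4}).

For~(\ref{h3}) we count the pairs $\rho,\wt\rho\in\Gamma\cap\cR^2$ with $\rho-\wt\rho=q\nu$, $\nu\in\Gamma$. A member of $\Gamma\cap\cR^2$ is determined by its first coordinate, so $\nu_1=0$ gives $\va(L)$ pairs. Otherwise $0<|\nu_1|<L/q$, and given $\nu_1$ there are at most $\theta^2L\psi(q\nu_1)$ choices of $\rho_1$. Moreover, $\sigma\nu_1$ must be congruent modulo $L$ to an integer of absolute value less than $L/q$. With $L'=L/(\nu_1,L)>q$, this has probability at most
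$$\frac2{\va(L')}\big|\{1\leq t<L'/q:(t,L')=1\}\big|\ll\min\Big(\frac{\psi(L')}q,\ \frac1q+\frac{\sum_{d|L'}1}{\va(L')}\Big)\ll q^{-1/2}.$$
Here we use the first bound if $q\geq\sqrt{L'}$ and the second one otherwise. Summing over $\nu_1$ gives $O(\va(L)^2\psi(q)q^{-3/2})$, which proves~(\ref{h3}).

For~(\ref{h4}) write $q=q'q''$, where all primes of $q'$ divide $L$ and $(q'',L)=1$. We may let $\sigma$ run over the units modulo $q'L$. The $q^2$ cosets of $q\Gamma$ are then described by prescribing $\rho_1$ modulo $q$, $\rho_2$ modulo $q''$, and $r$ modulo $q'$ in the congruence $\rho_2\equiv\sigma\rho_1+Lr\pmod{q'L}$. So the sum over a coset has the form $\sum_nf_1(n)\ov{f_2(\sigma n)}$, where $f_1,f_2$ are functions on the units modulo $q'L$, bounded by~1 and independent of $\sigma$, and $f_1$ is the restriction of $\beta_1$ to a class modulo $q$. Writing $\widehat f(\chi)=\sum_nf(n)\chi(n)$ for $\chi$ modulo $q'L$, we get
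$$\E_\sigma\Big|\sum_nf_1(n)\ov{f_2(\sigma n)}\Big|^2=\frac1{\va(q'L)^2}\sum_\chi|\widehat f_1(\chi)|^2|\widehat f_2(\chi)|^2\leq\max_\chi|\widehat f_1(\chi)|^2.$$
This is at most $\va(Q)^2\|\beta\|_K^2$ with the fixed number $K=qL/Q$, and~(\ref{unif}) gives~(\ref{h4}).
\end{proof}

\begin{Lemma}\label{ldense}
We have $\Theta_\cs\ll w^{-1/6}+o(1)$.
\end{Lemma}
\begin{proof}
Give each $\cs$-free 2-configuration the mass $(\theta^4HQ)^{-1}$, and call this measure $\mathfrak m$. Then $\Theta_\cs=\int|Z_\cs|^2\,d\mathfrak m$, and Corollary~\ref{ctuples} with $k=5$ gives
\beq\label{third}
\int|Z_\cs|^3\,d\mathfrak m\ll1.
\eeq
We regard $G=(P_1,P_2)$ as a matrix with rows $\bx,\by$ and determinant $\Delta$. Call $\Delta$ {\em good} if $Q/w\leq|\Delta|\leq12Q$ and there is a prime $p\in[\log Q,Q^{1/4}]$ with $p|\Delta$, $p^2\nmid\Delta$ and $p\nmid L$. Call $G$ {\em good} if $\Delta$ is good and both rows are primitive.

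The primes $p\geq\log Q$ dividing $L$ satisfy $\sum1/p=o(1)$. Hence, by Lemma~\ref{lfund}, only $O(Q/w)+o(Q)$ values $|\Delta|\leq12Q$ are not good. By Lemmas~\ref{lshape}(ii) and~\ref{lcount} and by~(\ref{moments}), they carry mass $O(w^{-1/2})+o(1)$. Next, a prime dividing a row of $G$ divides $\Delta$ and is not in $\cs$. On a shape with contents at most $w$, such a prime $p$ divides a row for a proportion at most $2/p$ of the classes of $g$ modulo $p$. By Lemma~\ref{lequi} with $n=Lp$, the configurations with an imprimitive row have mass $\ll(HQ)^{-1}\sum\psi(\cd)^C\eta^*+o(1)$. So, by Lemma~\ref{lcount}, the configurations which are not good have mass $O(w^{-1/2})+o(1)$. In view of~(\ref{third}) and H\"older's inequality, it is now enough to prove that
\beq\label{goal}
\int_{G\ {\rm good}}|Z_\cs|\,d\mathfrak m=o(1).
\eeq

Let $P=(\xi,\zeta)$ be $\cs$-free, and let $\rho,\rho'\in\cR^2$ be the reductions of $\zeta\bx$ and $\xi\by$ modulo $L$. The numbers $\zeta x_i$ and $\xi y_i$ lie in the same cell for $i=1,2$ if and only if~(\ref{defE}) holds and $\rho_i,\rho'_i$ lie in the same cell for $i=1,2$. In that case
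$$\kappa(P_1,P)\ov{\kappa(P_2,P)}=\beta(\rho_1)\ov{\beta(\rho_2)}\,\ov{\beta(\rho'_1)}\beta(\rho'_2).$$
Cut each cell of $[s,s+L)$ into $K$ almost equal intervals, where $K$ is fixed and large in terms of $w$. By~(\ref{cramer}), for good $G$ the number $\xi/M$ varies by $O(w/K)$ on each product of four such intervals. Replace $\omega(\xi/M)$ by one of its values on each product. This affects only the terms with $M/2\leq\xi\leq3M$, so by Corollary~\ref{ctuples} with $k=3$ it changes the integral in~(\ref{goal}) by $O(w/K)$. After the change, $\theta^2QZ_\cs(G)$ is a combination of $O_{w,K}(1)$ sums $\Psi(G)$ with coefficients in $[0,1]$.

Since $K$ is arbitrary, Lemma~\ref{lequi} with $n=L|\Delta|$ reduces~(\ref{goal}) to
\beq\label{goal2}
\sum_{\Delta>0\ {\rm good}}\Phi(\Delta)=o(\theta^6Q^2).
\eeq
For each good $\Delta$ choose a prime $p$ as in the definition. If $R\leq p<2R$, then $Q/(2wR)\leq\Delta/p\leq12Q/R$. We sum Lemma~\ref{lremove} over this range and over $R=2^j\log Q\leq Q^{1/4}$. It follows that replacing $\Phi(\Delta)$ by $\Phi(\Delta/p)/p$ in~(\ref{goal2}) costs at most $O_w(Q^2/\sqrt{\log Q})=o(\theta^6Q^2)$. By Lemma~\ref{lhash} and~(\ref{moments}), the new sum is
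$$\ll_w\theta^6Q\sum_{\Delta\leq12Q}\psi(\Delta)\Big(\sum_{q|\Delta,\ q>q_*}q^{-1/3}+o(1)\Big)\ll\theta^6Q^2\big(q_*^{-1/4}+o(1)\big).$$
As $q_*$ is arbitrary, (\ref{goal2}) follows.
\end{proof}

Lemmas~\ref{lcs}, \ref{ltransfer} and~\ref{ldense} show that
$$\limsup\frac{|S|\log^2X}{MN}\ll_\delta u^2\big(e^{-u}+w^{-1/6}\big)^{1/8}.$$
The left side depends on neither $w$ nor $u$. Letting $w\to\infty$ and then $u\to\infty$, we arrive at the following estimate.

\begin{Prop}\label{pbil}
Assume~(\ref{rangeQ}) and~(\ref{unif}), and fix $0<\delta\leq1/4$. Then the sums~(\ref{bil}) are $o(MN/\log^2X)$, uniformly in $\alpha$, $(a_m)$, $(b_l)$ and in $M\geq X^\delta$, $N\geq MX^\delta$, $MN\leq X$.
\end{Prop}

\section{Periodic functions on the primes of short intervals}\label{sprimes}
In this section an integer is called {\em rough} if it has no prime factor $p\leq X^\delta$. We assume that $\alpha$ vanishes on the cells which are not contained in $[1,X]$.

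\begin{Lemma}\label{lrough}
We have $\sum_{n\ {\rm rough}}\alpha(n)\beta(n)\ll\big(\delta^{-1}e^{-1/(8\delta)}+o(1)\big)X/\log X$.
\end{Lemma}
\begin{proof}
Let $V_0=\prod_{p\leq X^\delta}(1-1/p)$ and $A=\lceil X/L\rceil+1$. By the Cauchy-Schwarz inequality, the square of the absolute value of the sum is
$$\ll\frac XQ\sum\beta(r)\ov{\beta(r')}\,\big|\{0\leq a<A:\ r+aL,\ r'+aL\mbox{ are rough}\}\big|,$$
where $r,r'\in\cR$ lie in the same cell. The terms $r=r'$ of the last sum give $O(XV_0)=o(XV_0^2Q)$. If $h=r-r'\neq0$, then Lemma~\ref{lfund} with $D=X^{1/4}$ and~(\ref{euler}) show that the cardinality equals
$$A(V_0/\theta)^2\Big(1+O\big(\psi(h)^C(\eta(h)+e^{-1/(4\delta)})\big)\Big)+O(X^{1/2}).$$
Each $h$ arises from at most $\theta^2L\psi(h)$ pairs. By~(\ref{moments}), the error terms add up to $O(XV_0^2Q(w^{-1/2}+e^{-1/(4\delta)}))$. The main terms add up to $o(XV_0^2Q)$, by~(\ref{unif}) applied to the principal character modulo $L$. Since $w$ is arbitrary, the lemma follows.
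\end{proof}

\begin{Th}\label{tblocks}
For each $\vep>0$ there is $K\geq1$ with the following property. Let $X\geq3$, and let $Q$ and $s$ be integers with $K\log^2X\leq Q\leq X^{1/K}$. If $\beta:\Z\to\C$ is $Q$-periodic, $|\beta|\leq1$ and $\|\beta\|_K\leq1/K$, then
$$\sum_{a\in\Z}\ \Big|\sum_{\substack{p\leq X\\ aQ\leq p-s<(a+1)Q}}\beta(p)\Big|\leq\vep\pi(X).$$
\end{Th}
\begin{proof}
We may assume that $-Q<s\leq0$. A sequence of counterexamples with $K\to\infty$ would satisfy~(\ref{rangeQ}) and~(\ref{unif}). The cells at the two ends of $[1,X]$ contribute $O(Q)$. So it is enough to show that $\sum_p\alpha(p)\beta(p)=o(X/\log X)$ under our standing assumptions.

Let $d_j(n)$ be the number of ordered factorizations of $n$ into $j$ factors larger than~1. Linnik's identity (\cite{Iw-Ko}, Chapter~13) says that $\sum_{j\geq1}(-1)^{j-1}d_j(n)/j$ equals $1/i$ if $n=p^i$, and $0$ otherwise. For rough $n\leq X$ only $j\leq1/\delta$ occur. Splitting off the first factor when $j\geq2$, we obtain
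$$\sum_p\alpha(p)\beta(p)=\sum_{n\ {\rm rough}}\alpha(n)\beta(n)+\sum_{m,l}a_mb_l\,\alpha(ml)\beta(ml)+O(\sqrt X),$$
where $a_m,b_l\ll_\delta1$ are supported on rough integers larger than $X^\delta$.

Split the double sum into ranges $(M,2M]\times(N,2N]$ with $M,N\in\{2^iX^\delta:i\geq0\}$ and $MN\leq X$. Each piece is $O_\delta(MN/\log^2X)$, and $\sum MN\ll X\log X$. Fix $0<\delta'<\delta$. The pieces with $X^{-\delta'}<N/M<X^{\delta'}$ add up to $O_\delta(\delta'X/\log X)$. To the others we apply Proposition~\ref{pbil} with $\delta'$ in place of $\delta$, interchanging $m$ and $l$ if necessary. They add up to $o(X/\log X)$. Now let $\delta'\to0$, use Lemma~\ref{lrough}, and let $\delta\to0$.
\end{proof}

\begin{Remark}\em
The conclusion is false for $\beta=1$. For a nonprincipal character $\beta$ it is a statement about primes in progressions in very short intervals, on which our method gives no information. The exponent~2 in the range of $Q$ comes from the condition $V^2Q\to\infty$: a cell should contain many products $ml$ of rough numbers with $m$ in one dyadic range.
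\end{Remark}

\section{Sequences of finite rank and Dirichlet characters}\label{schar}
From now on, $(q_k)$ is an increasing sequence of positive integers with $q_k|q_{k+1}$. A sequence $f:\Z\to\C$ has {\em rank at most $r$ along} $(q_k)$ if, for each $k$, it is a concatenation of words of length $q_k$ among which at most $r$ are different. For a character $\chi$ modulo $L$ we write $\wt\chi=\psi(L)\chi$, so that $|\wt\chi|$ has mean~1. We will replace $\wt\chi$, step by step, by characters to smaller and smaller moduli.

\begin{Lemma}\label{lstep}
Let $\chi$ be a character to a large modulus $L$, and let $q|L$, $q\geq\log L$. Put $w=[\log\log L]$ and $L'=(L,q\cdot w!)$. There is $\chi'$, either zero or a character modulo $L'$, such that for all $s\in\Z$ and all $|v(j)|\leq1$
$$\E_{a\bmod L/q}\Big|\sum_{0\leq j<q}v(j)\,(\wt\chi-\wt\chi')(s+aq+j)\Big|^2\ll q^2w^{-1/3}.$$
\end{Lemma}
\begin{proof}
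Write $L=L_1L_2$ and $\chi=\chi_1\chi_2$, where the primes of $L_1$ divide $q\cdot w!$ and those of $L_2$ do not. Let $n=s+aq+j$. As $a$ varies, $n$ modulo $L_2$ is uniform and independent of $n$ modulo $L_1$. As $a$ and $j$ both vary, $n$ runs over all residues modulo $L$, whence
\beq\label{weights}
\E_a\sum_j|\wt\chi_1(n+h)\wt\chi_1(n)|\leq q\psi(h)\quad\mbox{for }h\neq0.
\eeq
For $h=0$ the left side equals $q\psi(L_1)$.

Let $\epsilon\in\{0,1\}$ be the mean of $\wt\chi_2$, and let $\gamma(h)$ be the mean of $\wt\chi_2(n+h)\ov{\wt\chi_2(n)}$. Expanding the square, we find
\beq\label{step1}
\E_a\Big|\sum_jv(j)(\wt\chi-\epsilon\wt\chi_1)(n)\Big|^2\leq q\psi(L)+q\sum_{0<|h|<q}\psi(h)|\gamma(h)-\epsilon|.
\eeq
If $\chi_2$ is principal, then $\gamma(h)-1\ll\psi(h)^C\eta(h)$ by~(\ref{euler}). Otherwise $\chi_2$ has a component of conductor $p^c>1$ with $p>w$. The corresponding factor of $\gamma(h)$ is $\psi(p)^2p^{-c}$ times the Ramanujan sum of $h$ modulo $p^c$, so $|\gamma(h)|\leq\psi(h)(4/p+\one_{p|h})$. In both cases~(\ref{step1}) is $O(q^2w^{-1/2})$.

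The numbers $L_1$ and $L'$ have the same prime factors. So, if the conductor of $\chi_1$ divides $L'$, we can take $\chi'=\epsilon\chi_1$. Otherwise we take $\chi'=0$, and we have to bound the same mean square for $\wt\chi_1$. Now $\chi_1$ has a component $\chi_p$ of conductor $p^c\nmid q\cdot w!$, and $c\geq2$. Let $p^i$ be the exact power of $p$ in $q$, and let $c'=\max(i,\lceil c/2\rceil)$. Since $p^{c-i}>w$, we have $m:=p^{c-c'}\geq w^{1/3}$. The map $t\mapsto\chi_p(1+tp^{c'})$ is an additive character of order $m$. Hence, for $p\nmid n$,
$$\chi_p(n+tp^{c'})=\chi_p(n)\,e(\lambda tn^{-1}/m),$$
where $p\nmid\lambda$ and the inverse is taken modulo $m$. By changing $a$ we can add any multiple of $p^{c'}$ to the $p$-component of $n$ and leave its other components fixed. It follows that $\E_a\chi_1(n+h)\ov{\chi_1(n)}=0$ unless $m|h$. By~(\ref{weights}), the mean square is at most $q\psi(L)+q\sum_{0<|h|<q,\,m|h}\psi(h)\ll q^2w^{-1/3}$.
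\end{proof}

\begin{Prop}\label{pchar}
Assume~(\ref{growth}), and let $r\geq1$, $\vep>0$. There is $d\geq1$ with the following property. Let $\chi$ be a character whose modulus $L$ is divisible by some $q_k\geq\log L$. Then there is a $d$-periodic function $\chi^\flat$ with $|\chi^\flat|\leq d$ such that
$$\Big|\sum_{n\in I}f(n)\big(\wt\chi(n)-\chi^\flat(n)\big)\Big|\leq\vep L$$
for every interval $I$ of length at most $L$ and every $f$ of rank at most $r$ with $|f|\leq1$.
\end{Prop}
\begin{proof}
Let $L_*$ be a large integer. Start with $\chi^{(0)}=\chi$ and $L_0=L$. As long as $\chi^{(i)}\neq0$ and $L_i>L_*$, apply Lemma~\ref{lstep} to $\chi^{(i)}$, with $q$ equal to the least $q_k\geq\log L_i$, to obtain $\chi^{(i+1)}$ and $L_{i+1}$. This is allowed at each step, because $q$ divides $L_{i+1}$ and the next value of $q$ divides the present one.

By~(\ref{growth}), $q\leq\exp\sqrt{\log L_i}$. Hence $L_{i+1}\leq\exp(2\sqrt{\log L_i})$, and $\log\log L_{i+1}\leq\frac23\log\log L_i$. Cut $f$ into its words of length $q$, and use Lemma~\ref{lstep} and the Cauchy-Schwarz inequality for each of the at most $r$ different words. The two incomplete words at the ends of $I$ contribute $O(q\psi(L_i))$. As $L_i|L$, we obtain
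$$\sum_{n\in I}f(n)\big(\wt\chi^{(i)}(n)-\wt\chi^{(i+1)}(n)\big)\ll rL(\log\log L_i)^{-1/6}.$$
These bounds grow geometrically with $i$, and their sum is $O(rL(\log\log L_*)^{-1/6})$. This is at most $\vep L$ if $L_*$ is large enough. We take $d=L_*!$ and let $\chi^\flat$ be the last $\wt\chi^{(i)}$.
\end{proof}

\section{On the prime number theorem for subshifts of finite rank}\label{spnt}
We say that a subshift $Y$ has {\em finite rank along} $(q_k)$ if there is $r$ such that, for each $k$, all points of $Y$ are concatenations of words from a set of at most $r$ words of length $q_k$.

Let $Y$ be uniquely ergodic, with invariant measure $\mu$, and assume that its {\em rational eigenfunctions are continuous}: each eigenvalue of $(Y,\mu,T)$ which is a root of unity has a continuous eigenfunction. For $d\geq1$, the eigenfunctions with eigenvalues of order dividing $d$ then split $Y$ into finitely many clopen sets, on each of which $T^d$ is ergodic. Every $T^d$-invariant probability measure is at most $d\mu$, so $T^d$ is uniquely ergodic on each of these sets. Thus, for $F\in C(Y)$, the limit
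\beq\label{Fd}
F_d=\lim_{N\to\infty}\frac1N\sum_{n<N}F\circ T^{dn}
\eeq
is uniform, and $F_d$ is locally constant and $T^d$-invariant.

\begin{Th}\label{tpnt}
Assume that $q_k|q_{k+1}$ and $\log q_{k+1}=o(\sqrt{q_k})$. Let $Y$ be a uniquely ergodic subshift of finite rank along $(q_k)$ whose rational eigenfunctions are continuous. Then, for each $F\in C(Y)$ and uniformly in $y\in Y$, both limits below exist and
$$\lim_{X\to\infty}\frac1{\pi(X)}\sum_{p\leq X}F(T^py)=\lim_{n\to\infty}\frac1{\va(n!)}\sum_{\substack{a\bmod n!\\(a,n!)=1}}F_{n!}(T^ay).$$
\end{Th}
\begin{proof}
By uniform approximation and scaling, we may assume that $|F|\leq1/2$ and that $F(y)$ depends only on $y(-\ell),\ldots,y(\ell)$. Fix $\vep>0$, and let $K$ be an integer given by Theorem~\ref{tblocks} for $\vep/r^3$. For $y'\in Y$, the product of $n\mapsto F(T^ny')$ with the indicator of a residue class of modulus at most $K$ has rank at most $Kr^{2\ell+1}$. Apply Proposition~\ref{pchar} with this rank and with $1/(5K^2)$ in place of $\vep$. Let $d$ be any common multiple of $K!$ and of the resulting period, and put $F^*=F-F_d$.

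Let $Q=q_k$ be large, let $\chi$ be a character modulo $L=jQ$, $j\leq K$, and let $A$ be a progression of difference at most $K$ inside an interval of length $Q$. By~(\ref{Fd}), the sequence $F_d(T^ny')$ is a limit of averages of sequences $F(T^ny'')$, $y''\in Y$. So the estimate of Proposition~\ref{pchar} holds for it too, and
$$\Big|\sum_{n\in A}F^*(T^ny')\big(\wt\chi(n)-\chi^\flat(n)\big)\Big|\leq\frac{2L}{5K^2}.$$
The averages of $F^*$ along progressions of difference $d$ tend to zero uniformly. Therefore $\sum_{n\in A}F^*(T^ny')\chi^\flat(n)=o(Q)$ as $k\to\infty$. Since $\va(L)\leq K\va(Q)$, we get, uniformly in $y'$, $\chi$ and $A$,
\beq\label{small}
\Big|\sum_{n\in A}F^*(T^ny')\chi(n)\Big|\leq\Big(\frac2{5K}+o(1)\Big)\va(Q).
\eeq

Now let $X$ be large, and let $Q$ be the least $q_k\geq K\log^2X$. Then $q_{k-1}<K\log^2X$, so $\log Q=o(\log X)$ by~(\ref{growth}). Cut $y\in Y$ into words of length $Q$. As $F^*$ is locally constant, the values of $F^*(T^ny)$ on one of the corresponding intervals are determined by three consecutive words. Hence there are at most $r^3$ functions $\beta$ of period $Q$ such that, on each interval, $F^*(T^ny)$ agrees with one of them.

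On any one of these intervals, each $\beta$ has the form $F^*(T^ny')$ with $y'$ a shift of $y$. A progression $A$ meets at most two intervals, so~(\ref{small}) gives $\|\beta\|_K\leq1/K$. Theorem~\ref{tblocks}, applied to each $\beta$, now yields $|\sum_{p\leq X}F^*(T^py)|\leq\vep\pi(X)$.

The sequence $F_d(T^ny)$ is $d$-periodic. By the prime number theorem for the modulus $d$,
$$\limsup_{X\to\infty}\ \sup_{y\in Y}\Big|\frac1{\pi(X)}\sum_{p\leq X}F(T^py)-\frac1{\va(d)}\sum_{\substack{a\bmod d\\(a,d)=1}}F_d(T^ay)\Big|\leq\vep.$$
This holds with $d=n!$ for all large $n$, and the theorem follows.
\end{proof}

\begin{Remark}\em
Theorem~\ref{tpnt} includes the primitive substitutions of constant length, cf.\ \cite{Mu}. It also applies to Toeplitz subshifts of finite rank along $(q_k)$ which satisfy its hypotheses, whether or not they are regular, cf.\ \cite{Fr-Ka-Le}.
\end{Remark}

\section{Generalized Morse sequences along the primes}\label{smorse}
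Let $x=b^0\times b^1\times\ldots$ be continuous. Every point of $\co(x)$ is a concatenation of the block $b^0\times\ldots\times b^{k-1}$ and its image under $\tau$, so $\co(x)$ has finite rank along $(q_k)$.

By ergodicity, each eigenfunction satisfies $F\circ\tau=\pm F$, and the minus sign is excluded by the continuity of $x$. So the eigenfunctions come from the factor $y\mapsto y+Ty$ (mod~2). This factor is generated by a Toeplitz sequence with at most one unfilled place in each period $q_k$. Such a sequence is regular, so the eigenfunctions are continuous \cite{Ja-Ke}. Moreover, $F_d=0$ for all $d$ whenever $F\circ\tau=-F$. Finally, all sequences of the Thue-Morse type are continuous.\footnote{The number $q_k^{-1}|\sum_{n<q_k}(-1)^{x(n)}e(nt)|$ is a product of $k$ factors, none larger than~1. Two consecutive blocks $01$ contribute at most $\max_v|\sin v\sin2v|<1$. So it tends to zero uniformly in $t$, which gives both strict ergodicity and the absence of atoms.} Theorem~\ref{tpnt} therefore has the following consequence.

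\begin{Cor}\label{cmorse}
Let $x$ be a continuous generalized Morse sequence, for instance one of the Thue-Morse type, with $\log q_{k+1}=o(\sqrt{q_k})$. Then $(\co(x),T)$ satisfies a PNT, and the limit~(\ref{pnt}) is zero whenever $F\circ\tau=-F$. In particular, uniformly in $y\in\co(x)$,
$$|\{p\leq X:y(p)=0\}|=\big(\tfrac12+o(1)\big)\pi(X).$$
\end{Cor}

We finish by showing that exponential growth cannot be allowed. As in the Toeplitz examples of \cite{Ab-Ka-Le} and \cite{Fr-Ka-Le}, the symbols still free at a given stage are chosen to produce a bias.

\begin{Prop}\label{pcounter}
For each $c>0$ there is a sequence $x$ of the Thue-Morse type, with $\log q_{k+1}\leq cq_k$ for all large $k$, such that $\frac1{\pi(X)}\sum_{p\leq X}(-1)^{x(p)}$ does not converge.
\end{Prop}
\begin{proof}
The blocks are chosen in stages. At stage $m$ we first append $m$ blocks $01$. Let $B$ be the product of all blocks chosen so far, and let $q=|B|$. Take $j$ large, $Q=2^jq$ and $X=Q[e^{cQ}/Q]$. Let $B'$ be the product of $j$ independent random blocks, each equal to $00$ or $01$ with probability $1/2$. For $1\leq a<X/Q$ put
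$$S_a=\sum_{aQ\leq p<(a+1)Q}(-1)^{(B\times B')(p-aQ)}.$$
Let $N_a$ be the number of primes in this sum, and $N_a^*$ the number of those among them with no other prime within distance $q$.

The random signs $(-1)^{B'(i)}$, $0\leq i<2^j$, are orthonormal. Hence $\E S_a^2\geq N_a^*$, and $\E|S_a|\geq N_a^*/N_a$ when $N_a>0$. The sieve bound $O(\psi(h)X/\log^2X)$ for the number of pairs of primes below $X$ with difference $h$ shows that, as $j\to\infty$,
$$\sum_aN_a^*=(1+o(1))\pi(X),\qquad\sum_aN_a^2\ll\pi(X)+\frac{XQ}{\log^2X}\ll_c\pi(X).$$
By the Cauchy-Schwarz inequality, $\E\sum_a|S_a|\geq(\sum_aN_a^*)^2/\sum_aN_a^2\geq\gamma\pi(X)$, where $\gamma>0$ depends only on $c$.

Fix $B'$ with $\sum_a|S_a|\geq\gamma\pi(X)$ and append its $j$ factors. Then append one block $b$ of length $X/Q$ with $b(0)=0$ and $(-1)^{b(a)}S_a=(-1)^m|S_a|$ for $a\geq1$. Whatever is done at the later stages,
$$(-1)^m\sum_{p<X}(-1)^{x(p)}\geq\gamma\pi(X)-Q\geq\frac\gamma2\pi(X).$$
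So the averages do not converge. At each step either $q_{k+1}=2q_k$ or $q_{k+1}\leq e^{cq_k}$, which gives the required growth.
\end{proof}

\end{document}
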